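\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Self-Shrinkers in Every Regular Homotopy Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every immersion of a closed surface into $\RR^3$ is regularly homotopic to infinitely many pairwise non-congruent self-shrinkers.
\end{abstract}

\maketitle

\section{Introduction}

A self-shrinker is an immersion $F$ of a surface into $\RR^3$ that solves
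\[
\Delta_g F=-\tfrac12F^\perp ,
\]
where $g$ is the induced metric and $\perp$ denotes the normal part. Mean curvature flow contracts such a surface by dilations, and by the work of Huisken~\cite{Hu} these flows model its singularities. Drugan~\cite{D} constructed a self-shrinking $S^2$ that is immersed and not embedded. We prove that the topology of an immersion never obstructs the existence of a self-shrinker.

\begin{theorem}\label{main}
Let $f$ be an immersion of a closed connected surface $\Sigma$, orientable or not, into $\RR^3$, and let $\eta>0$. Then $f$ is regularly homotopic to infinitely many pairwise non-congruent self-shrinkers $F:\Sigma\to\RR^3$ with $2-\eta<|F|<2+\eta$. None of them is an embedding, and none factors through a covering of degree greater than one.
\end{theorem}

The case $\Sigma=S^2$ contains Drugan's theorem. Other cases include both Boy surfaces, every class of Klein bottles, and, in each positive genus, the orientable classes that contain no embedding.

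Drugan and Kleene~\cite{DK} extended~\cite{D} to infinitely many immersed spheres and tori of revolution, and Brendle~\cite{B} proved that an embedded self-shrinking $S^2$ is round. Closed embedded examples of positive genus include Angenent's torus~\cite{A}, the high genus surfaces of M{\o}ller~\cite{Mo} and of Kapouleas and McGrath~\cite{KM}, and Palasek's non-rotational torus~\cite{Pa}. All of these, and their coverings, are orientable.

We join many copies of the round self-shrinker by very small complete minimal surfaces, which we call necks. The pattern of the connections is a tree, so all of the topology lies in the necks. Approximating each copy of the sphere by a sum of Green's functions is Kapouleas' linearized doubling method~\cite{K,KM}. For catenoidal necks, Chu and Stern~\cite{CS} observed that the matching conditions are the critical point equations of a Coulomb energy, and our energy extends theirs. Traizet~\cite{T} used related balancing conditions in $\RR^3$.

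In Section~\ref{necks} we find a nondegenerate neck for each of the four generators in Pinkall's classification of immersed surfaces~\cite{P}. In Section~\ref{gluing} we reduce the gluing to a finite-dimensional variational problem. In Section~\ref{tree} we solve that problem on a tree chosen so that each end of each given neck carries nearly a prescribed force. Theorem~\ref{main} is proved in Section~\ref{end}.

\begin{remark}
The number of spheres is large, so the proof says nothing about the least Gaussian area in a class. It uses the Weierstrass representation and does not extend to higher dimensions.
\end{remark}

\section{The Necks}\label{necks}

We use the following results from~\cite{P}. An immersion $f$ of a closed surface $\Sigma$ has a form $q_f:H_1(\Sigma;\ZZ_2)\to\ZZ_4$ with $q_f(x+y)=q_f(x)+q_f(y)+2\,x\cdot y$. Its value on a simple closed curve counts the half twists of the immersed band around the curve, and a reflection of $\RR^3$ changes its sign. The forms of $f$ and $f'$ are isomorphic if and only if $f$ is regularly homotopic to $f'\circ\phi$ for some diffeomorphism $\phi$. Every form is an orthogonal sum of copies of four \emph{basic forms}. Two are on $\RR P^2$, with value $\pm1$ on the generator. The other two are on the torus, with values $(0,0,2)$ and $(2,2,2)$ on the nonzero classes.

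Write points of $\RR^3$ as $(y,t)\in\RR^2\times\RR$, and put $r=|y|$. A \emph{model} is a non-planar minimal immersion $X$ of a finitely punctured closed connected surface $M$, each of whose ends $e$ is a graph
\[
t=-a_e\log r+c_e+O(1/r)
\]
over the exterior of a disk. Since $t$ is harmonic and non-constant, the \emph{weights} $a=(a_e)$ have sum zero and do not all vanish. The model is \emph{nondegenerate} if its bounded Jacobi fields all come from translations and rotation about the $t$-axis. The catenoid is nondegenerate, as its Gauss map is a conformal diffeomorphism of the sphere. The form of a model is that of the closed surface obtained by capping the truncated ends with disks.

Fix a line field $Z$ along $X$ that is transverse to $X$ and vertical on the ends, and a metric $\hat g$ on $M$ equal to $r^{-2}|dy|^2$ on the ends. We vary $X$ by sections $w$ of $Z$, which on the ends are functions. Let $J$ be the Hessian operator of area with respect to $L^2(\hat g)$. For $0<\nu<1$, let $\mathcal Y_\nu$ be the space of sections of class $C^{0,1/2}(\hat g)$ with weight $r^{-\nu}$ on the ends. Let $\mathcal X_\nu$ be the space of $C^{2,1/2}$ sections that lie in $\alpha_e\log r+\beta_e+r^{-\nu}C^{2,1/2}(\hat g)$ on each end, for some constants $\alpha_e,\beta_e$.

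Take a basis $K_j$ of the Jacobi fields coming from horizontal translations and the rotation, and fix smooth compactly supported sections $k_j$ that are $L^2$-dual to it. Let $\Pi$ be the orthogonal projection of vectors indexed by the ends onto those with sum zero. The next proposition adapts the deformation theory of P\'erez and Ros~\cite{PR}. It is proved in the appendix.

\begin{proposition}\label{family}
Let $X$ be a nondegenerate model with weights $a^0$, $|a^0|=1$. For $a$ in an open cone about $a^0$ in $\{\sum a_e=0\}$ there are nondegenerate models $X_a$ with weights $a$, such that $X_{a^0}=X$ and $X_{\lambda a}=\lambda X_a$. For $|a|=1$, the difference $X_a-X\in\mathcal X_{1/2}$ depends smoothly on $a$, and, with $J_a$ the operator of $X_a$, the map
\begin{equation}\label{iso}
(w,\mu)\mapsto\Big(J_aw-\sum\mu_jk_j,\ \Pi\alpha,\ \sum\beta_e,\ \big(\langle w,k_j\rangle\big)_j\Big)
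\end{equation}
is an isomorphism for every $\nu\in(0,1)$, where $w\in\mathcal X_\nu$ and the first entry lies in $\mathcal Y_\nu$.
\end{proposition}

The rest of this section proves the following.

\begin{proposition}\label{blocks}
Each basic form is the form of a nondegenerate model.
\end{proposition}

\subsection{Jacobi fields and spinors}

We use the spinor representation (see~\cite{KS})
\begin{equation}\label{W}
X=\re\int\big(s_2^2-s_1^2,\ i(s_1^2+s_2^2),\ 2s_1s_2\big)\,dz .
\end{equation}
Here $s_1\sqrt{dz}$ and $s_2\sqrt{dz}$ are meromorphic spinors on a closed Riemann surface, with simple poles and with no zero or pole in common. Formula~\eqref{W} defines a model with ends at the poles, provided that on all cycles
\[
\oint s_1^2\,dz=\overline{\oint s_2^2\,dz},\qquad \re\oint s_1s_2\,dz=0 .
\]

\begin{lemma}\label{spinor}
Let $\varphi N$ be a bounded Jacobi field of such a model, with $N$ the unit normal. Then $\mu=-\varphi\,\overline{N_z\cdot X_z}/|X_z|^2$ extends smoothly over the ends. Suppose $V\partial_z$ is a smooth vector field on the closed surface with $V_{\bar z}=\mu$. Then $Y=\varphi N+2\re(VX_z)$ is, up to a constant, the derivative of~\eqref{W} in a meromorphic direction $(\dot s_1,\dot s_2)$. The poles of $\dot s_i$ are at most double and lie among those of $s_i$, and the forms
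\[
s_1\dot s_1\,dz,\qquad s_2\dot s_2\,dz,\qquad (s_1\dot s_2+s_2\dot s_1)\,dz
\]
have no residues.
\end{lemma}

\begin{proof}
Both $N$ and $\varphi$ extend smoothly over an end $z=0$. There $X_z$ has a double pole, so $\mu$ is $z^2$ times a smooth function. The equation for $V$ says that $Y_z\cdot X_z=0$. Thus $Y$ preserves conformality and minimality to first order, and hence is harmonic. The quadratic map in~\eqref{W} is a local biholomorphism from $\CC^2\setminus0$ to the null cone, so $Y_z$ determines holomorphic $\dot s_1,\dot s_2$ away from the ends.

At an end, write $V=V_0+O(|z|^3)$ with $V_0$ holomorphic. The field $2\re(V_0X_z)$ corresponds to $\dot s_i=V_0s_i'+V_0's_i/2$ and changes no residue. The rest of $Y$ is bounded and harmonic, so its contributions to the three forms are regular. Since one of $s_1,s_2$ has a pole, its contributions to $\dot s_1,\dot s_2$ are regular too.
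\end{proof}

\subsection{Two tori}

We start from the Hoffman--Meeks deformation of Costa's surface (see~\cite{HK}). For $A,B>0$ with $A+B=1$, take the rectangular torus
\[
y^2=x(x-A)(x+B),\qquad dz=dx/(2y).
\]
Its half-periods are $\omega_1\in\RR$ and $\omega_2\in i\RR$, and $x=\wp-\wp(\omega_1+\omega_2)$. For $\rho,\kappa>0$ set
\[
v=y/\sqrt x,\qquad \ell=\rho(x+B)-(x-A),\qquad s_1=\kappa\sqrt x,\qquad s_2=\ell/(\kappa v).
\]
The height in~\eqref{W} is $\rho\log|x-A|-\log|x+B|$, which is single-valued, and
\[
\kappa^2s_2^2=\frac{\rho^2}{A}\,x(z+\omega_1)-\frac1B\,x(z+\omega_2)-2\rho .
\]
Let $-u_1<0$ and $u_2>0$ be the means of $x$ along the real and imaginary periods. The period conditions are
\begin{equation}\label{per}
\frac{\rho^2}{A}-\frac1B=\rho\Big(\frac1{u_2}-\frac1{u_1}\Big),\qquad \kappa^4=\rho\Big(\frac1{u_1}+\frac1{u_2}\Big).
\end{equation}
They determine $\rho,\kappa$ analytically in $B\in(0,1)$, and we get models $M_B$. At $B=1/2$ we have $\rho=1$, and the model is Costa's surface. It is embedded, and $z\mapsto iz$ is induced by an isometry of $\RR^3$~\cite{HK}. Its bounded Jacobi fields form a four-dimensional space~\cite{N}, so it is nondegenerate. By upper semicontinuity of nullity on the closed torus, so is $M_B$ for $B$ near $1/2$.

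Costa's surface can be capped to an embedded torus, so its form is $(0,0,2)$. The class with value $2$ is fixed by $z\mapsto iz$, so it is the class of $2\omega_1\pm2\omega_2$. Let $\widetilde M_B$ be the double cover whose lattice is generated by these two vectors. For $B$ near $1/2$ its form is $2$ on both generators, and hence is $(2,2,2)$.

\begin{claim}
$\widetilde M_B$ is nondegenerate for $B\ne1/2$ close to $1/2$.
\end{claim}

\begin{proof}
If $\rho=A/B$, then~\eqref{per} gives $1/B+1/u_1=1/A+1/u_2$. This fails as $B\to0$, because
\[
\frac1{u_2}=\int_0^A\frac{dx}{|y|}\Big/\int_0^A\frac{x\,dx}{|y|}=O\big(\log(1/B)\big).
\]
By analyticity, $\rho\neq A/B$ for $B\ne1/2$ close to $1/2$.

It suffices to rule out bounded Jacobi fields that are odd under the deck transformation. For such a field $\mu$ has mean zero, so Lemma~\ref{spinor} applies with an odd $V$. As $s_1,s_2$ are odd, $\dot s_1,\dot s_2$ are functions on the original torus. Their poles force
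\[
\dot s_1=\kappa(\alpha x+\alpha'),\qquad \dot s_2=\frac{\beta y+P(x)}{\kappa v^2},\qquad \deg P\le2 .
\]
The residue of $s_1\dot s_1dz$ at $x=\infty$ gives $\alpha'=\alpha(B-A)/2$. Next,
\[
(s_1\dot s_2+s_2\dot s_1)\,dz=\frac{\beta x+(\alpha x+\alpha')\ell}{2\sqrt x\,v^2}\,dx+\frac{P}{2v^3}\,dx .
\]
The residues at $x=A,-B,\infty$ give $2\beta A+\alpha\rho=0$, $2\beta B+\alpha=0$, and $\deg P\le1$. Hence $\alpha=\beta=0$.

Finally, $s_2\dot s_2dz$ is now a multiple of $\ell P\,dx/(\sqrt x\,v^4)$. At $B=1/2$, the vanishing of its two residues reads $P'=3P(1/2)=-3P(-1/2)$, which forces $P=0$. The same holds for nearby $B$. Thus $Y$ is constant and odd, so it vanishes.
\end{proof}

\subsection{A projective plane}

We split the end of Meeks' minimal M\"obius strip~\cite{Me} into five horizontal catenoidal ends. The splitting is governed by
\[
\sigma_1(v)=\frac{v-\alpha}{(v-x_1)(v-x_2)(v-x_3)},\qquad \sigma_2(v)=\frac{v^2+p_1v+p_0}{v^2-1}.
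\]
The forms $\sigma_i^2dv$ have no residues exactly when
\begin{equation}\label{res}
\frac1{x_j-\alpha}=\sum_{k\ne j}\frac1{x_j-x_k}\quad(j=1,2),\qquad p_1=0,\quad p_0=3 .
\end{equation}
The first two equations hold when $x_1,x_2,x_3$ form an equilateral triangle with center $\alpha$. Their Jacobian in $(\alpha,x_3)$ is then a nonzero multiple of $(1-\omega^2)^2-(1-\omega)^2\ne0$, where $\omega=e^{2\pi i/3}$. We take these solutions, with the triangle oriented like $(1,i\sqrt3,2+i\sqrt3)$.

Let $\rho\in\CC^5$ list the residues of $C\sigma_1\sigma_2\,dv$ at $x_1,x_2,x_3,1,-1$, where $C\in\CC\setminus0$. The residue theorem, applied to this form and to $(\int\sigma_1^2dv)\,\sigma_2^2dv$, shows that $\rho$ lies in
\[
\mathcal V=\Big\{\sum\rho_j=0,\ Q(\rho)=0\Big\},\qquad Q(\rho)=\rho_1^2+\rho_2^2+\rho_3^2-\rho_4^2-\rho_5^2 .
\]

\begin{claim}\label{real}
There is a point $(C,x_1,x_2)$ at which $\rho=\rho^0$ is real, the finite zeros and poles of $\sigma_1,\sigma_2$ are distinct and nonzero, and $(C,x_1,x_2)\mapsto\rho$ is a local biholomorphism to $\mathcal V\setminus0$.
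\end{claim}

\begin{proof}
On $\{\sum\rho_j=0\}$ the form $Q$ has signature $(2,2)$. So $\mathcal V$ is irreducible of dimension three, is smooth away from $0$, and has Zariski dense real points. For $j\le3$ we have $\rho_j=C\sigma_2(x_j)/(3(x_j-\alpha))$. Near $(x_1,x_2)=(1,i\sqrt3)$, the ratios $\rho_3/\rho_1$ and $\rho_2/\rho_3$ are therefore nonvanishing multiples of $x_1-1$ and $x_2-i\sqrt3$. Hence our rational map has rank three generically. The points with the last two properties in the claim form a nonempty Zariski open set. Its image contains a nonempty Zariski open subset of $\mathcal V$, and so contains a real point.
\end{proof}

Let $I(z)=-1/\bar z$ and $h^*=\overline{h\circ I}$. For small $\delta>0$ put $S_1(z)=\delta^{-2}\sigma_1(z/\delta)$, $S_2(z)=\sigma_2(z/\delta)$, and
\begin{equation}\label{ansatz}
s_1=c(1+bz)S_1S_2^*,\qquad s_2=\frac iz\,s_1^*=i\bar c\,(z-\bar b)\,z^{-2}S_1^*S_2 .
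\end{equation}
The relation $s_2=is_1^*/z$ makes $dX$ invariant under $I$. We work near the parameters of Claim~\ref{real}, and near values of $b,c$ with $|b|=1$ and $-i\bar b|c|^2=C$. There the zeros and poles of $s_1,s_2$ are all distinct.

In the variable $v=z/\delta$, the functions $\delta^2s_1$ and $s_2$ extend smoothly to $\delta=0$, where they equal $c\sigma_1$ and $-i\bar b\bar c\sigma_2$. By the implicit function theorem at~\eqref{res}, we can choose $\alpha,x_3,p_0,p_1$ smoothly in $(\delta,x_1,x_2,b,c)$ so that $s_1^2dz$ has no residue at $\delta x_1,\delta x_2$ and $s_2^2dz$ has none at $\pm\delta$. By the symmetry and the residue theorem, $s_i^2dz=df_i$ for rational functions $f_i$.

Let $\mathbf r\in\CC^5$ list the residues of $s_1s_2dz$ at $\delta x_1,\delta x_2,\delta x_3,\delta,-\delta$. The other five residues are their conjugates. The vector $\delta\mathbf r$ is smooth at $\delta=0$, where it equals $\rho$ with $C=-i\bar b|c|^2$. Define $m$ and $n$ by
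\[
im=\sum\mathbf r_j=\frac1{2\pi i}\oint_{|z|=1}s_1s_2\,dz,\qquad n=Q(\mathbf r)=\frac1{2\pi i}\oint_{|z|=1}f_2\,df_1 .
\]
Both are real, because $I$ preserves the oriented unit circle, $I^*(s_1s_2dz)=\overline{s_1s_2dz}$, and $I^*df_1=-\overline{df_2}$. Both are smooth at $\delta=0$. There $s_1=c(1+bz)/z^2$ and $s_2=i\bar c(z-\bar b)$, which for $|b|=1$ is Meeks' strip, and
\[
m=|c|^2(1-|b|^2),\qquad n=\tfrac13|c|^4(6|b|^2-1-3|b|^4).
\]

Choose a linear map $\pi:\CC^5\to\CC^3$ with real coefficients that gives coordinates on $\mathcal V$ at $\rho^0$, and put $\zeta=\pi(\delta\mathbf r)$. By Claim~\ref{real} and the formula for $m$, we may use $(\delta,\zeta,m,\arg c)$ as parameters. Take $\zeta=\pi(\rho^0)$, $m=0$, and $\delta>0$ small. The functions $(\pi,\sum,Q)$ are coordinates on $\CC^5$ near $\rho^0$ that commute with conjugation, and they are real at $\delta\mathbf r$. Hence $\mathbf r$ is real. So $X$ has no periods and descends to a model on $\RR P^2$ with five ends.

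\begin{claim}
This model is nondegenerate for small $\delta$.
\end{claim}

\begin{proof}
Lift a bounded Jacobi field to the sphere. There $V_{\bar z}=\mu$ is always solvable, and by averaging we take $V$ invariant under $I$. Lemma~\ref{spinor} gives a vector $\dot s_1$ tangent to the manifold of spinors with five simple poles, and $\dot s_2=i\dot s_1^*/z$. Every spinor near $s_1$ takes the form~\eqref{ansatz} after a rotation of the sphere, which serves to place two poles at opposite points of the real axis. So we may assume $\dot s_1$ is tangent to~\eqref{ansatz}. As no residue varies, it is given by a variation of $(\delta,\zeta,m,\arg c)$ with $\dot{\mathbf r}=0$. Thus $\dot m=0$, $\dot\zeta=\zeta\dot\delta/\delta$, and
\[
0=\dot n=(\dot\delta/\delta)\big(\delta\,\partial_\delta n+D_\zeta n[\zeta]\big).
\]
At $\delta=m=0$, scaling $c$ shows that $D_\zeta n[\zeta]=2n=\frac43|c|^4\ne0$. Hence only $\arg c$ varies, and this rotates $X$ about the $t$-axis.
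\end{proof}

This model and its mirror image carry the two forms on $\RR P^2$. Proposition~\ref{blocks} is proved.

\begin{remark}
Minimal projective planes with catenoidal ends were constructed by Hamada and Kato~\cite{HaK}. Their examples, like ours, show that the statement quoted in~\cite{KS}, that embedded ends of a minimal projective plane are planar, does not hold for all numbers of ends.
\end{remark}

\section{Connecting the Necks and the Spheres}\label{gluing}

Self-shrinkers are the minimal surfaces of $e^{-|x|^2/4}|dx|^2$. Under $x=2e^tp$, with $p\in S^2$, this metric is a constant multiple of
\[
\bar g=\Omega(t)(g_{S^2}+dt^2),\qquad \Omega=\exp(1+2t-e^{2t})=1-2t^2+O(t^3).
\]
The Jacobi operator of $\{t=0\}$ is $\Delta+4$, which is invertible. Define $G$ by $(\Delta+4)G(p,\cdot)=-2\pi\delta_p$. In a stereographic coordinate $y$ centered at $p$, with $g_{S^2}=(1+r^2/4)^{-2}|dy|^2$, we have $G=-\log r+\gamma+O(r^2\log r)$ for a constant $\gamma$.

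A \emph{configuration} has finitely many \emph{sheets}, which are copies of $S^2$, and finitely many \emph{necks} $b$. Each neck has a family of models from Proposition~\ref{family}, and each end of each neck is assigned to a sheet. The parameters $\xi$ are the weights $a^b$ and rotations $R_b\in SO(3)$. The rotation $R_b$ carries a fixed stereographic chart to a chart $y$ centered at a point $p_b$. We put $p_e=p_b$ for the ends of $b$, and require the points $p_e$ on each sheet to be distinct.

The area of $X_a$, with its ends cut off at a large radius $r$, is
\begin{equation}\label{area}
\sum_e(\pi r^2+\pi a_e^2\log r)+\mathcal B(a)+O(|a|^{5/2}r^{-1/2})
\end{equation}
for a smooth function $\mathcal B$. Set $W(a)=\frac\gamma2|a|^2-\sum a_ec_e(a)-\mathcal B(a)/2\pi$. Scaling gives
\begin{equation}\label{scale}
W(\lambda a)=\lambda^2\big(W(a)-\tfrac12|a|^2\log\lambda\big).
\end{equation}
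In particular, a catenoid of \emph{size} $\tau>0$, meaning one with weights $\pm\tau$, has $W=\tau^2(c_0-\log\tau)$ for a constant $c_0$. The energy of a configuration is
\[
E(\xi)=\sum_bW_b(a^b)+\sum_{\{e,e'\}}a_ea_{e'}G(p_e,p_{e'}),
\]
where the second sum runs over pairs of distinct ends on a common sheet.

Consider a sequence $\ep\to0$, and for each $\ep$ a set of parameters for some configuration. We call these sets \emph{tame} if the following hold uniformly. The models come from a fixed finite list. There are at most $\ep^{-o(1)}$ sheets and necks. We have $|a^b|=\ep^{1+o(1)}$, and $a^b/|a^b|$ stays in a fixed compact subset of its cone. Points on a common sheet are at least $\ep^{o(1)}$ apart. We write $O^*(x)$ for a quantity bounded by $C_\nu\ep^{-\nu}x$ for every $\nu>0$.

\begin{proposition}\label{reduce}
For small $\ep$ there is a smooth function $\Phi$ near a tame set such that $\Phi-E$ and its first two derivatives in $(a/\ep,R)$ are $O^*(\ep^{17/8})$. At each critical point $\xi$ of $\Phi$, a perturbation of size $O^*(\ep^{5/4})$ of the surface $\Sigma_\xi$ below is minimal for $\bar g$.
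\end{proposition}

\subsection{The initial surface}

On a sheet let $u=\sum a_eG(p_e,\cdot)$, summed over its ends. Near $p_e$,
\[
u=-a_e\log r+U_e+O^*(\ep r),\qquad U_e=\gamma a_e+\sum_{e'\ne e}a_{e'}G(p_e,p_{e'}).
\]
Place $X_{a^b}+(0,h_b)$ in the chart $(y,t)$ of $b$. Here $h_b$ is chosen so that the mismatches $\delta_e=U_e-c_e-h_b$ have sum zero over the ends of $b$.

Fix a cutoff $\chi_e$, a function of $r/\sqrt\ep$, equal to $0$ for $r\le\sqrt\ep$ and to $1$ for $r\ge2\sqrt\ep$. Interpolate with $\chi_e$ from the graph of the end $e$ to the graph of $u$. This gives a closed immersed surface $\Sigma_\xi$. On the transition annulus its height is
\begin{equation}\label{height}
-a_e\log r+c_e+h_b+\delta_e\chi_e+O^*(\ep^{5/4}).
\end{equation}

Choose $d=\ep^{o(1)}$ so that the disks $r\le4d$ on each sheet are disjoint. Extend $Z$ vertically over the sheets. Extend $\hat g$ conformally, as $r^{-2}|dy|^2$ out to $r=d$ and as $d^{-2}g_{S^2}$ beyond $r=2d$. This metric has bounded geometry and area $O^*(1)$. We use its unweighted norms: $C^{2,1/2}$ for sections $w$ of $Z$, and $C^{0,1/2}$ for gradients.

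The mismatches are only $O^*(\ep)$, so we subtract a term from the area to cancel their effect. Put $\ell_e(w)=\int\nabla w\cdot\nabla\chi_e$ and $D=\ell_e(\chi_e)$, and note that $\ell_e(\log r)=2\pi$. With $t$ the height of $\Sigma_\xi+w$, define
\[
\Lambda_b=\Pi\big(2\pi a_e+\ell_e(t)\big)_{e\in b},
\]
\[
\cF(\xi,w)=\operatorname{Area}_{\bar g}(\Sigma_\xi+w)-4\pi\,\#\{\text{sheets}\}-\frac1{2D}\sum_b|\Lambda_b|^2 .
\]

\begin{lemma}\label{error}
$\nabla_w\cF(\xi,0)=O^*(\ep^{5/4})$ and $\cF(\xi,0)=-2\pi E(\xi)+O^*(\ep^{9/4})$.
\end{lemma}

\begin{proof}
Where $r\le\sqrt\ep$, the surface is minimal for the Euclidean metric, from which $\bar g$ differs by $O(r^2+t^2)$. The gradient there is $O^*(\ep^{3/2})$. Outside the transition annuli we have $(\Delta+4)u=0$, and the nonlinear terms contribute $O^*(\ep^2)$. On an annulus, \eqref{height} shows that the gradient of area is $-\delta_e\hat\Delta\chi_e+O^*(\ep^{5/4})$. It also gives $\Lambda_b=D(\delta_e)+O^*(\ep^{5/4})$, so the last term of $\cF$ cancels the leading part.

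For the value, we subtract from each piece the area of its projections to the sheets, and discard terms that are $O^*(\ep^{9/4})$. Put $r_0=\sqrt\ep$. By~\eqref{area}, the part $r\le r_0$ of a neck contributes $\pi|a|^2\log r_0+\mathcal B(a)$. On the rest, integration by parts gives
\[
\tfrac12\int(|\nabla u|^2-4u^2)=\pi\sum a_e(U_e-a_e\log r_0).
\]
The term $\delta_e\chi_e$ adds $-2\pi a_e\delta_e+D\delta_e^2/2$, and the last term of $\cF$ removes $D\delta_e^2/2$. Since $\sum_{e\in b}a_eh_b=0$, the total is
\[
-\pi\sum a_eU_e+2\pi\sum a_ec_e+\sum\mathcal B(a^b)=-2\pi E.\qedhere
\]
\end{proof}

\subsection{The linearized equation}

Let $\cL$ be the Hessian operator of $\cF(\xi,\cdot)$ at $0$. From now on the $k_j$ range over all necks.

\begin{lemma}\label{linear}
For each $f$ there is a unique solution of $\cL w=f+\sum\mu_jk_j$ with all $\langle w,k_j\rangle=0$, and $\|w\|+|\mu|=O^*(\|f\|)$.
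\end{lemma}

\begin{proof}
The problem has index zero, so the estimate suffices. Write $\approx$ for equality up to $O^*(\|f\|+\ep^{1/8}\|w\|)$, and let $(\sigma_e)=D^{-1}\Pi(\ell_e(w))$ on each neck. Up to coefficients that are $O^*(\ep^{1/2})$, the Hessian of area is $J_a$ where $r\le\ep^{1/2}$. To the same accuracy, it is $-(\Delta+4)$ times the ratio of the area forms of $g_{S^2}$ and $\hat g$ where $r\ge\ep^{3/4}$.

Hence $\hat\Delta(w-\sigma_e\chi_e)\approx0$ on the cylinder $\ep^{3/4}\le r\le\ep^{1/4}$, whose length is $O^*(1)$. The nonzero Fourier modes of a harmonic function decay exponentially away from the boundary of a cylinder, so
\[
w\approx\alpha_e\log r+\beta_e+\sigma_e\chi_e\qquad\text{for }\ep^{5/8}\le r\le2\ep^{3/8}.
\]
Applying $\ell_e$ gives $\ell_e(w)\approx2\pi\alpha_e+D\sigma_e$, and therefore $\Pi\alpha\approx0$.

Extend $w$ from a neck to the whole model, by interpolating to $\alpha_e\log r+\beta_e$ on $\ep^{5/8}\le r\le2\ep^{5/8}$. The extension solves $J_aw=\sum\mu_jk_j+f'$. Here $f'\approx0$ for $r\le2\ep^{5/8}$, and $f'=O^*(\|w\|)(|a|/r)^{3/2}$ beyond. Apply~\eqref{iso} with $\nu$ arbitrarily small. We get $\mu\approx0$, and $w\approx c_bT_b$ on the neck for a constant $c_b$. Here $T_b$ is the bounded Jacobi field that is orthogonal to the $k_j$ and tends to $1$ on every end. In particular $\alpha_e\approx0$ and $\beta_e\approx c_b$.

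Now extend $w$ from a sheet over each disk $r\le\ep^{3/8}$ by the constant $\beta_e+\sigma_e$, again interpolating. Green's representation for $\Delta+4$ gives $w\approx0$ on the sheet, so $\beta_e+\sigma_e\approx0$. Summing over the ends of $b$ gives $c_b\approx0$, and then $\sigma_e\approx0$. Thus $\sup|w|\approx0$. Schauder estimates give $\|w\|\approx0$, and we absorb the term $\ep^{1/8}\|w\|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{reduce}]
Enlarge the tame set to a tame neighborhood of radius $\ep^{o(1)}$ in the variables $(a/\ep,R)$. Fix in each model a compact core that contains the supports of the $k_j$ and outside which $Z$ is vertical. Identify nearby surfaces $\Sigma_\xi$ by the identity on the cores, by a radial stretch next to them, by the coordinate $y$ out to $r=d$, and by the identity of the sheets beyond $r=2d$.

With these identifications, all derivatives of fixed order of $\ep^{-2}\cF$ and $\ep^{-1}\nabla_w\cF$ in $(a/\ep,R,w/\ep)$ are $O^*(1)$ for $\|w\|\le\ep^{9/8}$. On the cores this follows by scaling, as $\bar g$ is rotation invariant. Elsewhere it holds because the integrand $\Omega(t)\sqrt{1+|\nabla t|^2}-1$ vanishes to second order at the zero function, $t$ and its $\hat g$-derivatives are $O^*(\ep)$, and $r\ge\ep^{1+o(1)}$.

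By Lemmas~\ref{error} and~\ref{linear} and the contraction principle, there is a unique $w(\xi)$ in this ball with
\[
\nabla_w\cF\in\operatorname{span}\{k_j\},\qquad \langle w,k_j\rangle=0 .
\]
It is smooth, $\|w\|=O^*(\ep^{5/4})$, and the derivatives of $w/\ep$ in the parameters are $O^*(1)$. Put $\Phi=-\cF(\xi,w(\xi))/2\pi$. Then $\ep^{-2}(\Phi-E)$ is $O^*(\ep^{1/4})$ and has fourth derivatives $O^*(1)$. Interpolation on segments of length $\ep^{1/16}$ gives the stated bound.

Let $\xi$ be critical for $\Phi$. Then $\cF$ is stationary under every variation $(\dot a,\dot R,\dot w)$ with $\dot w\perp k_j$. Modulo tangent fields, such a variation moves the immersion by a section of $Z$.

We claim that this section $\varphi$ and the vector $\dot a$ can both be prescribed, with $\dot p_b=O^*(|\dot a|+\|\varphi\|)$. We need only choose $\dot R$ so that $\varphi$ minus the motion caused by $(\dot a,\dot R)$ is orthogonal to the $k_j$; this difference is then $\dot w$. Turn $R_b$ about $p_b$ at unit speed, or move $p_b$ at speed $|a^b|$. On the core of $b$, rescaled by $1/|a^b|$, this produces the rotation and horizontal translation fields of the model up to $O^*(\ep^{1/4})$. By~\eqref{iso}, their pairing with the $k_j$ has full rank, uniformly. The other rescaled cores move only through the heights $h$, by $O^*(\ep)$. So the linear system for $\dot R$ is solvable with the claimed bound.

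First take $\varphi=0$ and $\dot a=\Lambda$. The area and the height functions over the annuli do not vary, while the motion of $\chi_e$ changes $\ell_e(t)$ by $O^*(\ep^{1/2}|\dot p_b|)$. Hence
\[
0=\Lambda\cdot\dot\Lambda=\big(2\pi+O^*(\ep^{1/2})\big)|\Lambda|^2,
\]
so $\Lambda=0$. The last term of $\cF$ is therefore stationary. Taking $\varphi$ arbitrary shows that the area is stationary too.
\end{proof}

\section{A Balanced Tree}\label{tree}

The function $G$ is bounded below and has mean $-1/8$. Also $\Delta G\le C$ as a distribution. Hence, for small $s$, the average of $G(\cdot,q)$ over the circle of radius $s$ about $p$ is at most
\begin{equation}\label{avg}
\min\{G(p,q)+Cs^2,\ \log(1/s)+C\}.
\end{equation}
We use two special kinds of sheets. A \emph{hub} carries $N$ catenoids and produces the small scale. A \emph{collector} adds the effects of several hubs to produce a prescribed force.

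\subsection{Hubs and collectors}

For $w\in(0,\infty)^N$ and distinct points $p_1,\dots,p_N$, let
\[
H(w,p)=\sum_jw_j^2\Big(c_0+\log\frac{|w|}{w_j}\Big)+\sum_{i<j}w_iw_jG(p_i,p_j),\qquad -L=\inf_{|w|=1}H .
\]
The lower bound on $G$ gives $L\le CN$. Equal weights at random points give $L\ge N/17$ for large $N$.

\begin{lemma}\label{hub}
If $|w|=1$ and $H+L\le N^{-1/2}$, then $w_j=(1+o(1))N^{-1/2}$ and $G(p_i,p_j)\le C\sqrt N$ for all $i\neq j$, uniformly as $N\to\infty$. In particular the infimum is attained.
\end{lemma}

\begin{proof}
By homogeneity, $H+L|w|^2\ge0$ for all $w$. Let $V=\sum w_iG(p_i,\cdot)$ and $V_j=V-w_jG(p_j,\cdot)$. Adding a point $q$ of weight $t\le1$ to the points other than $p_j$ changes $H+L|w|^2$ by
\[
Lt^2+tV_j(q)+O\big(t^2(1+\log(1/t))\big)=Lt^2+tV_j(q)+o(1+Lt^2).
\]
Let $V$ attain its minimum $-v$ at $q$, so that $0<v\le C\sqrt N$, and put $t=v/(2L)$. Replacing $(w_j,p_j)$ by $(t,q)$ lowers $H+L|w|^2$ by at most $N^{-1/2}$. Thus
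\[
Lw_j^2+w_jV_j(p_j)\le Lt^2+tV_j(q)+o(1+Lw_j^2).
\]
Here $V_j(q)\le-v+Cw_j$, and~\eqref{avg} with $s=1/N$ gives
\[
-v\le V_j(p_j)+w_j(\log N+C)+o(1).
\]
It follows that $L(w_j-t)^2=o(1+Lw_j^2)$. So $w_j=t+o(N^{-1/2})$ for every $j$, and $|w|=1$ gives the first assertion.

Next move $p_j$ to a random point at distance $1/N$. By~\eqref{avg}, the mean change of $H$ is at most $w_iw_j(\log N+C-G(p_i,p_j))+CN^{-2}$. It is also at least $-N^{-1/2}$, which gives the second assertion.
\end{proof}

For $k$ points put $\mathcal E(p)=\sum_{i<j}G(p_i,p_j)$, $\mathcal E_k=\min\mathcal E$, and $U=\sum_jG(p_j,\cdot)$.

\begin{lemma}\label{collector}
There is $\Gamma>0$ such that the conditions
\begin{equation}\label{col}
\mathcal E(p)\le\mathcal E_k+1,\qquad U(q)\le\min U+1
\end{equation}
imply $U(q)=-k\Gamma+o(k)$, uniformly as $k\to\infty$.
\end{lemma}

\begin{proof}
Averaging over subsets shows that $e_k=\mathcal E_k/\binom k2$ is nondecreasing. Random points show that $e_k\le-1/8$. Let $-\Gamma$ be the limit. Then $U(q)\ge\mathcal E_{k+1}-\mathcal E_k-1\ge ke_k-1$. On the other hand, some $i$ has $\sum_{j\ne i}G(p_j,p_i)\le(k-1)e_k+2/k$. Averaging about $p_i$ with $s=1/k$ gives $\min U\le(k-1)e_k+\log k+C$.
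\end{proof}

For fixed $k$, the conditions~\eqref{col} define a compact set of distinct points $p_1,\dots,p_k,q$.

\subsection{The critical point}

Fix finitely many nondegenerate models, the \emph{main necks}, all of whose weights are nonzero. For each one, with weights $a^0$, fix a closed ball $\{|\alpha-a^0|\le\varrho\}$ in its cone on which no weight vanishes. Let $m$ be large and put $k_e=\lfloor m|a_e^0|\rfloor$. We build a tree as follows.

Assign each end $e$ of a main neck to its own sheet, a collector. Attach $k_e$ catenoids to this collector, each by the end whose weight has the sign of $a_e^0$. For each main neck, select one catenoid on one collector with $a_e^0>0$, and attach the free ends of the selected catenoids to one common hub. Give every other catenoid a hub of its own. Finally, attach more catenoids to each hub until it has $N$, with weights of a single sign on the hub. The free end of each added catenoid goes to a new sheet, a \emph{leaf}.

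\begin{proposition}\label{critical}
Fix $m$ large, and let $N\to\infty$. Put
\[
\ep=e^{-L-1/2},\qquad \tau=\ep/\sqrt N,\qquad \lambda=m\Gamma\tau/L .
\]
For large $N$, the function $\Phi$ of this tree has a critical point in a tame set. At this point each catenoid on a hub has size $(1+o(1))\tau$, and each main neck has weights $\lambda\alpha$ with $|\alpha-a^0|\le\varrho$.
\end{proposition}

\begin{proof}
Write the sizes on a hub as $\tau_j=\ep e^\theta w_j$, with $|w|=1$ and $|\theta|\le N^{-1/4}$. Let $z$ denote all parameters other than the $\theta$'s. Let $\mathcal D$ be the set of $z$ such that:
\begin{enumerate}
\item $H+L\le N^{-1/2}$ on each hub;
\item \eqref{col} holds on each collector, with $q$ the position of the main neck;
\item $|\alpha-a^0|\le\varrho$ for each main neck.
\end{enumerate}
Since the configuration is a tree, we can move the points on one sheet at will, by rotating each branch attached to it. This preserves the relative positions on all other sheets. In particular $\mathcal D$ is nonempty. By Lemma~\ref{hub} it is compact, and the parameters are tame.

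The energy is
\begin{align*}
E={}&\sum_{\text{hubs}}\ep^2e^{2\theta}\big(\tfrac12-\theta+H+L\big)+\sum_{\text{collectors}}\ \sum_{i<j}\tau_i\tau_jG(p_i,p_j)\\
&+\sum_{\text{main}}\Big(W(\lambda\alpha)+\lambda\sum_e|\alpha_e|\sum_j\tau_jG(p_j,q)\Big),
\end{align*}
where the innermost sum is taken on the collector of $e$. By~\eqref{scale}, the term of a main neck equals
\begin{equation}\label{mainterm}
\lambda^2L\big(\tfrac12|\alpha|^2-\alpha\cdot\beta+o(1)\big),\qquad \beta_e=-\operatorname{sign}(a_e^0)\frac{U(q)}{m\Gamma}.
\end{equation}
By Lemma~\ref{collector}, we can fix $m$ so that $|\beta-a^0|\le\varrho/4$ on $\mathcal D$.

The number of hubs is now fixed. In the variables $\theta$, the first sum has Hessian $-(2+o(1))\ep^2\operatorname{Id}$, and its derivative at $\theta=\pm N^{-1/4}$ is $\mp(2+o(1))N^{-1/4}\ep^2$. The other terms of $\Phi$ have first and second $\theta$-derivatives $O(\ep^2/N)$. So $\Phi(\cdot,z)$ has a unique maximum, which is interior and nondegenerate. Choose $z\in\mathcal D$ minimizing the smooth function $\max_\theta\Phi$. It remains to show that the inequalities defining $\mathcal D$ are strict at $z$.

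If equality holds in (1), replace $(w,p)$ on that hub by a minimizer of $H$. This lowers $E$ by $(1+o(1))\ep^2N^{-1/2}$. If $\mathcal E=\mathcal E_k+1$ on a collector, move its points to a minimizer of $\mathcal E$, and move $q$ to a minimum of $U$. This lowers $E$ by $(1+o(1))\tau^2$. If $U(q)=\min U+1$, move only $q$. This lowers $E$ by $(1+o(1))\lambda|\alpha_e|\tau$. If equality holds in (3), replace $\alpha$ by $a^0$. By~\eqref{mainterm}, this lowers $E$ by at least $(\varrho^2/4+o(1))\lambda^2L$.

Each move stays in $\mathcal D$ and lowers $E$ by at least $c\,\ep^2/N^2$ for all $\theta$, where $c>0$ is independent of $N$. Since $\Phi-E=O^*(\ep^{17/8})$, it lowers $\max_\theta\Phi$. This contradicts the choice of $z$.
\end{proof}

\section{A Self-Shrinker in Every Class}\label{end}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $q_f$ as a sum of basic forms, and take a model from Proposition~\ref{blocks} for each summand. By Proposition~\ref{family}, we may deform these models so that no weight vanishes. Use them as main necks, together with one more main neck, a catenoid. Choose this catenoid so small that, throughout the balls in (3), its maximal curvature is at least twice that of the other main necks.

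Propositions~\ref{reduce} and~\ref{critical} give a closed connected self-shrinker $F_N$ for every large $N$. On it $t=O^*(\ep)$, so $|F_N|\to2$ uniformly.

The sheets are planar domains and the configuration is a tree. Hence the surface is the connected sum of the capped main necks, and its homology is the orthogonal sum of theirs. On each core, $F_N$ is a $C^1$-small perturbation of a rescaled model in a chart, which we may take to preserve orientation. Therefore $q_{F_N}\cong q_f$. By Pinkall's theorem, $F_N$ composed with a diffeomorphism is regularly homotopic to $f$.

Consider two leaves of one hub, attached at $p_i$ and $p_j$. Outside the disks of radius $\ep^{1/4}$ about these points, their heights differ by
\[
\pm\big(\tau_iG(p_i,\cdot)-\tau_jG(p_j,\cdot)\big)+O^*(\ep^{5/4}).
\]
By Lemma~\ref{hub}, this has size $(\frac14+o(1))\tau L$ on the two boundary circles, with opposite signs. So the leaves meet, and $F_N$ is not an embedding.

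On the part $r\le\ep^{3/4}$ of a neck, the second fundamental form in $\bar g$ differs from that of the model by $O^*(\ep^{-3/4})$. Elsewhere it is $O^*(\ep^{-1/2})$. Passing to the Euclidean metric multiplies its norm by $\frac12+o(1)$, up to a bounded error. Since $\lambda/\tau\to0$, the curvature of $F_N$ attains its maximum only on this part of the main catenoid, on which $F_N$ is injective. A covering of degree greater than one would give two maximum points with the same image, so $F_N$ does not factor through one. Finally, the maximum is comparable to $1/\lambda$, which tends to infinity. Hence infinitely many of the $F_N$ are pairwise non-congruent.
\end{proof}

\section{Appendix: Deformations of a Model}

\begin{proof}[Proof of Proposition~\ref{family}]
We first show that~\eqref{iso} is an isomorphism for $X$. On normal components, $J$ is a multiple of the operator $\Delta+|\nabla N|^2$ of the closed surface, acting on the normal line bundle. On the ends, $J=-\hat\Delta+O(r^{-2})$. By the Fredholm alternative, for $f\in\mathcal Y_\nu$ the equation $Jw=f$ has a bounded solution exactly when $f$ is orthogonal to the bounded Jacobi fields. Fourier expansion on the ends shows that such a solution lies in $\mathcal X_\nu$, with $\alpha=0$.

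The bounded Jacobi fields are spanned by the $K_j$, which decay, and the vertical translation $T$, which equals $1$ on the ends. Green's formula gives
\[
\langle Jw,K_j\rangle=0,\qquad \langle Jw,T\rangle=-2\pi\sum\alpha_e\qquad(w\in\mathcal X_\nu).
\]
So the first two entries of~\eqref{iso} determine $\mu$ and $\alpha$. With these values the equation is solvable, uniquely up to $T$ and the $K_j$. The last two entries remove this ambiguity.

Let $\mathcal H(w)$ be the gradient of area at $X+w$. On an end with height $t$, it equals $-\hat\Delta t$ plus $r^{-2}$ times a smooth function of $1/r$, $\hat\nabla t$ and $\hat\nabla^2t$. Hence $\mathcal H$ is smooth from a neighborhood of $0$ in $\mathcal X_{1/2}$ to $\mathcal Y_{1/2}$. For unit vectors $a$ near $a^0$ with sum zero, the implicit function theorem solves
\[
\mathcal H(w)=\sum\mu_jk_j,\quad \Pi\alpha=a^0-a,\quad \sum\beta_e=0,\quad \langle w,k_j\rangle=0 .
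\]

Apply the first variation formula on $X+w$, cut off at radius $r$, to the horizontal translations and the rotation. The boundary terms are $O(r^{-1/2})$, so $\sum\mu_jk_j$ is orthogonal to these fields. As $w$ is small, this forces $\mu=0$. Thus $X_a=X+w$ is minimal. Its weights have sum zero, so they equal $a$.

The map~\eqref{iso} with $\nu=1/2$ remains an isomorphism for $a$ near $a^0$. This bounds the dimension of the space of bounded Jacobi fields of $X_a$ by that of $X$, so $X_a$ is nondegenerate. The first part of the proof now applies to $X_a$ for every $\nu$. We extend the family to a cone by scaling.
\end{proof}

\end{document}
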